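\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\KP}{\operatorname{KP}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\Lbar}{\overline{\Lambda}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Kgr}{K_0^{\mathrm{gr}}}

\begin{document}

\title{Recovering strong shift equivalence from graded graph algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
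We show that if two finite, locally convex $k$-graphs have graded Morita equivalent Kumjian--Pask algebras, then the $k$-graphs obtained by removing their sources have strong shift equivalent coordinate matrices. For directed graphs the converse holds as well. This classifies the Leavitt path algebras of finite graphs, over any field, up to graded Morita equivalence and up to graded isomorphism. It follows that Hazrat's graded classification conjectures are false, even for purely infinite simple algebras.
\end{abstract}

\maketitle

\section{Introduction}

Higher-rank graphs, or $k$-graphs, were defined by Kumjian and Pask \cite{KP}; the $1$-graphs are the path categories of directed graphs. Besides its $C^*$-algebra, a $k$-graph $\Lambda$ has a $\Z^k$-graded Kumjian--Pask algebra $\KP_K(\Lambda)$ over each field $K$ \cite{ACaHR,CFaH}. For a directed graph $E$ this is the Leavitt path algebra $L_K(E)$. Much of the theory depends on constructions that change a graph without changing the Morita equivalence class of its algebra. A basic one is due to Farthing \cite{Far}, who enlarges $\Lambda$ to a $k$-graph $\Lbar$ with no sources in a way that respects degrees. Here we take up the reverse question. What must two graphs have in common if their algebras are graded Morita equivalent?

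For directed graphs the question is tied to symbolic dynamics. Williams \cite{Wil} proved that two shifts of finite type are conjugate exactly when their matrices are \emph{strong shift equivalent}. He also introduced the weaker relation of \emph{shift equivalence}, which by a theorem of Krieger amounts to isomorphism of dimension groups together with their order and shift. Kim and Roush \cite{KR} showed that the two relations differ, even for primitive matrices. Graded Morita equivalence of Leavitt path algebras lies between them: it is implied by strong shift equivalence, and it implies shift equivalence because the dimension group is the graded Grothendieck group $\Kgr(L_K(E))$ \cite{BP,H2}.

Hazrat conjectured that graded Morita equivalence coincides with the weaker relation. More precisely, he conjectured that the ordered $\Z[t,t^{-1}]$-module $\Kgr(L_K(E))$ determines $L_K(E)$ up to graded Morita equivalence, and that together with the class of the identity it determines $L_K(E)$ up to graded isomorphism \cite{H1,H2}. These conjectures are surveyed in \cite{CH}, and the first is recorded as open in the recent paper \cite{ADN}. There is a good deal of evidence for them. They hold up to a twist by a locally inner automorphism \cite{AP}, and pointed order-preserving module maps lift to graded homomorphisms \cite{Arn,Vas}. The $C^*$-algebraic analogue is true for primitive matrices \cite{BK}. Conditions under which a shift equivalence does lift are given in \cite{ART,BDHR}. In the opposite direction, the known ways of obtaining a strong shift equivalence need extra data, such as an isomorphism that preserves the diagonal \cite{CR} or compatible bijections between sets of paths \cite{CDE}.

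We prove that no extra data is needed. If two finite, locally convex $k$-graphs have graded Morita equivalent algebras, then their coordinate matrices become strong shift equivalent once Farthing's construction has been applied (Theorem~\ref{thm:main}). For $k=1$ this gives a complete classification (Theorem~\ref{thm:graphs}). In particular, two finite directed graphs without sources have graded Morita equivalent Leavitt path algebras if and only if their edge shifts are conjugate. So the algebras see the stronger of Williams' two relations, and the example of Kim and Roush refutes both of Hazrat's conjectures (Theorem~\ref{thm:false}). For $k\ge2$ our condition is necessary but not sufficient.

The proof borrows Williams' idea of comparing two Markov partitions by refining one with shifted copies of the other; see also \cite{Wag}. We apply it to subalgebras. In the $\Z$-cover of a graded algebra, two presentations by graphs give two increasing chains $(\cC_n)$ and $(\cD_n)$ of direct sums of matrix algebras. The algebra generated by $\cC_0$ and $\cD_j$ is $\cC_0$ when $j$ is very negative and is $\cD_j$ when $j$ is large. In between it need not be semisimple. The new observation is that this does not matter. Its corners are finite dimensional, so its monoid of idempotents is free by the Krull--Schmidt theorem, and that is enough to produce the matrices of a strong shift equivalence.

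Section~\ref{sec:prelim} collects the definitions and a lemma on idempotents. Section~\ref{sec:main} contains the main theorems. Section~\ref{sec:examples} gives the counterexample to Hazrat's conjectures and two examples that show the limits of the method, and Section~\ref{sec:questions} lists some problems that remain.

\section{Preliminaries}\label{sec:prelim}

Throughout, $K$ is a field, and algebras and their homomorphisms are $K$-linear. We write $e_1,\dots,e_k$ for the generators of $\N^k$ and order $\Z^k$ coordinatewise.

We follow \cite{Far} for $k$-graphs. Thus $d$ is the degree functor, $\lambda\mu$ is defined when $s(\lambda)=r(\mu)$, and $v\Lambda^n$ is the set of paths with range $v$ and degree $n$. A vertex $v$ is a \emph{source} if $v\Lambda^{e_i}=\emptyset$ for some $i$. Most papers on Leavitt path algebras reverse the arrows, so our sources are their sinks. We call $\Lambda$ \emph{finite} if it has finitely many vertices and edges. It is \emph{locally convex} if $s(f)\Lambda^{e_j}\ne\emptyset$ whenever $i\neq j$, $f\in v\Lambda^{e_i}$ and $v\Lambda^{e_j}\neq\emptyset$. Every $1$-graph is locally convex. For $n\in\N^k$ put
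\[
\Lambda^{\le n}=\{\lambda: d(\lambda)\le n,\text{ and } s(\lambda)\Lambda^{e_i}=\emptyset \text{ whenever } d(\lambda)_i<n_i\}.
\]

\begin{definition}[\cite{CFaH}]
Let $\Lambda$ be a finite, locally convex $k$-graph. The \emph{Kumjian--Pask algebra} $\KP_K(\Lambda)$ is the universal algebra generated by elements $s_\lambda,s_\lambda^*$ $(\lambda\in\Lambda)$ such that
\begin{itemize}
\item[(KP1)] the $s_v=s_v^*$, $v\in\Lambda^0$, are mutually orthogonal idempotents;
\item[(KP2)] $s_\lambda s_\mu=s_{\lambda\mu}$ and $s_\mu^*s_\lambda^*=s_{\lambda\mu}^*$ when $s(\lambda)=r(\mu)$;
\item[(KP3)] $s_\lambda^*s_\mu=\delta_{\lambda,\mu}s_{s(\lambda)}$ for $n\in\N^k$ and $\lambda,\mu\in\Lambda^{\le n}$;
\item[(KP4)] $s_v=\sum_{\lambda\in v\Lambda^{\le n}}s_\lambda s_\lambda^*$ for $v\in\Lambda^0$ and $n\in\N^k$.
\end{itemize}
\end{definition}

We use the following facts from \cite{CFaH}. Each $s_v$ is nonzero, and $\sum_v s_v=1$. The algebra is $\Z^k$-graded, and its component of degree $n$ is spanned by the elements $s_\lambda s_\mu^*$ with $s(\lambda)=s(\mu)$ and $d(\lambda)-d(\mu)=n$.

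\begin{definition}\label{def:morita}
Two unital $\Z^k$-graded algebras are \emph{graded Morita equivalent} if they are graded isomorphic to the corners $pTp$ and $qTq$ of a unital graded algebra $T$, where $p$ and $q=1-p$ are idempotents of degree $0$ and $TpT=TqT=T$.
\end{definition}

By the graded Morita theorem \cite[Section~2.3]{H3}, this is the same as asking for a $K$-linear equivalence between the categories of graded modules that commutes with the shifts.

\begin{definition}\label{def:sse}
A matrix is \emph{admissible} if it is indexed by countable sets, has entries in $\N$, and each of its rows is nonzero and finitely supported. Matrices act on the right of row vectors. A \emph{$k$-system} $A=(A_1,\dots,A_k)$ is a tuple of commuting admissible square matrices on one index set; we do not distinguish systems that differ by a relabelling of this set. An \emph{elementary equivalence} from $A$ to $B$ is a pair $(R,S)$ of admissible matrices such that
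\[
A_i=RS,\quad B_i=SR \ \text{ for some } i,\qquad\text{and}\qquad A_jR=RB_j,\quad SA_j=B_jS\ \text{ for all } j.
\]
Then $(S,R)$ is an elementary equivalence from $B$ to $A$. We say that $A$ and $B$ are \emph{strong shift equivalent}, written $A\sim B$, if they are joined by a finite chain of elementary equivalences.

A \emph{pointed} system is a pair $(A,u)$, where $u$ is a finitely supported row vector over $\N$. On pointed systems, $\sim$ denotes the equivalence relation generated by $(A,u)\sim(B,uR)$ for $(R,S)$ as above.
\end{definition}

Taking $R=A_i$ and $S=I$ shows that
\begin{equation}\label{eq:shiftpoint}
(A,u)\sim(A,uA_i)\quad\text{for all } i.
\end{equation}
When $k=1$ the conditions involving $j$ are automatic, and for finite matrices we recover Williams' definition.

\begin{notation}\label{not:bar}
Let $\Lambda$ be a finite, locally convex $k$-graph, and let $\Lbar$ be the $k$-graph obtained by removing its sources \cite{Far} (see also \cite{Web}). A vertex of $\Lbar$ is determined by its projection onto $\Lambda^0$ and its distance from that projection. This identifies
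\[
\Lbar^0=\{(v,l)\in\Lambda^0\times\N^k: v\Lambda^{e_i}=\emptyset\text{ whenever } l_i>0\}.
\]
The edges of degree $e_i$ with range $(v,l)$ are as follows. If $v\Lambda^{e_i}\ne\emptyset$, there is one for each $f\in v\Lambda^{e_i}$, with source $(s(f),l)$. Otherwise there is just one, with source $(v,l+e_i)$. Nothing else about $\Lbar$ will be used.

We write $M_\Lambda=(M_1,\dots,M_k)$ for the $k$-system $M_i(w,w')=|w\Lbar^{e_i}w'|$, and $\one_\Lambda$ for the indicator vector of $\Lambda^0\times\{0\}$. If $\Lambda$ has no sources, the $M_i$ are its usual coordinate matrices. For a directed graph $E$, $M_E$ is the adjacency matrix of the graph obtained by adding an infinite head to each source.
\end{notation}

For a possibly nonunital algebra $\cE$, let $V(\cE)$ be the monoid of equivalence classes of finite idempotent matrices over $\cE$. Here $g$ and $g'$ are equivalent if $g=xy$ and $g'=yx$ for matrices $x,y$ over $\cE$, and addition is the block sum. Only the zero idempotent has class $0$. We call $\cE$ \emph{Hom-finite} if $a\cE b$ is finite dimensional for all $a,b\in\cE$. Subalgebras of Hom-finite algebras are Hom-finite.

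\begin{lemma}\label{lem:V}
Let $\cE$ be an algebra.
\begin{enumerate}
\item If $\cE$ is Hom-finite, then $V(\cE)$ is a free commutative monoid.
\item If in addition $\cE$ is generated as an ideal by a countable (respectively finite) set of idempotents, then the basis of $V(\cE)$ is countable (respectively finite).
\item Suppose that a subalgebra $\cC\subseteq\cE$ is a direct sum of algebras of finitely supported matrices over $K$, that $\cC\cE\cC\subseteq\cC$, and that $\cC$ generates $\cE$ as an ideal. Then $\cE$ is Hom-finite, and the inclusion induces an isomorphism $V(\cC)\to V(\cE)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider the category whose objects are the idempotent matrices over $\cE$, and in which the morphisms from $g$ to $g'$ are the matrices $x$ with $x=g'xg$. It is additive, its idempotents split, and its morphism spaces are finite dimensional. By the Krull--Schmidt theorem \cite{Kra}, every object is a finite direct sum of indecomposable objects, uniquely up to order and isomorphism. The isomorphism classes of objects are the elements of $V(\cE)$.

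(2) Suppose that a set $P$ of idempotents generates $\cE$ as an ideal. Then $\cE$ is spanned by $\cE P\cE$. So an idempotent matrix $g$ can be written as $g=xhy$, where $h$ is a diagonal matrix with entries in $P$. The matrices $gxh$ and $hyg$ show that $g$ is equivalent to the idempotent $hygxh$, which lies under $h$. Hence every basis element of $V(\cE)$ occurs in the class of some member of $P$, and each such class involves only finitely many.

(3) Let $P$ be the set of diagonal matrix units of $\cC$. For $h,h'\in P$ the space $h\cE h'=h\cC h'$ has dimension at most one. Since $\cE$ is spanned by $\cE P\cE$, it is Hom-finite. The idempotent $hygxh$ above has entries in $\cC$, so $V(\cC)\to V(\cE)$ is onto. If $g=xy$ and $g'=yx$ are idempotents over $\cC$, then $gxg'$ and $g'yg$ have entries in $\cC$ and also implement an equivalence between them. So the map is injective.
\end{proof}

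\section{Recovering the matrices}\label{sec:main}

Our aim in this section is to prove the next two theorems. For a finite directed graph $E$, we write $G_E$ for its boundary-path groupoid with its usual $\Z$-grading; the definition is recalled after Definition~\ref{def:groupoid}.

\begin{theorem}\label{thm:main}
Let $\Lambda$ and $\Gamma$ be finite, locally convex $k$-graphs.
\begin{enumerate}
\item If $\KP_K(\Lambda)$ and $\KP_K(\Gamma)$ are graded Morita equivalent, then $M_\Lambda\sim M_\Gamma$. If neither graph has sources, all the matrices in the chain can be taken to be finite.
\item If $\KP_K(\Lambda)$ and $\KP_K(\Gamma)$ are graded isomorphic, then $(M_\Lambda,\one_\Lambda)\sim(M_\Gamma,\one_\Gamma)$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{thm:graphs}
Let $E$ and $F$ be finite directed graphs.
\begin{enumerate}
\item $L_K(E)$ and $L_K(F)$ are graded Morita equivalent if and only if $M_E\sim M_F$. If $E$ and $F$ have no sources, this happens if and only if their two-sided edge shifts are conjugate.
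\item The following are equivalent:
\begin{enumerate}
\item $L_K(E)$ and $L_K(F)$ are graded isomorphic;
\item $(M_E,\one_E)\sim(M_F,\one_F)$;
\item $G_E$ and $G_F$ are isomorphic as graded topological groupoids.
\end{enumerate}
\end{enumerate}
\end{theorem}

We first attach $k$-systems to certain subalgebras of a covering algebra, and check that a $k$-graph gives back $M_\Lambda$ in this way. We then interpolate between the subalgebras coming from $\Lambda$ and from $\Gamma$.

\begin{notation}
Let $T=\bigoplus_{n\in\Z^k}T_n$ be a unital graded algebra. Let $\widetilde T$ be the algebra of finitely supported $\Z^k\times\Z^k$ matrices whose $(m,n)$ entry lies in $T_{n-m}$. For homogeneous $x\in T$, let $x[m]$ be the matrix with $x$ in position $(m,m+\deg x)$ and zeros elsewhere. Thus
\[
x[m]\,y[n]=\begin{cases}(xy)[m]&\text{if } n=m+\deg x,\\ 0&\text{otherwise.}\end{cases}
\]
The group $\Z^k$ acts on $\widetilde T$ by the automorphisms $\alpha_n(x[m])=x[m+n]$.
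\end{notation}

\begin{definition}\label{def:markov}
A subalgebra $\cE\subseteq\widetilde T$ is \emph{Markov} if it is Hom-finite, it is generated as an ideal by countably many idempotents, and $\alpha_{-e_i}(\cE)\subseteq\cE$ for all $i$. The \emph{system of $\cE$} consists of the matrices $A_i$ of the endomorphisms of $V(\cE)$ induced by the $\alpha_{-e_i}$.
\end{definition}

By Lemma~\ref{lem:V}, $V(\cE)$ is free on a countable basis. The basis is unique, being the set of nonzero elements that are not sums of two nonzero elements. An injective homomorphism between Markov subalgebras sends nonzero idempotents to nonzero idempotents, so its matrix is admissible. In particular $(A_1,\dots,A_k)$ is a $k$-system.

\begin{lemma}\label{lem:elementary}
Let $\cE$ and $\cF$ be Markov subalgebras of $\widetilde T$, with systems $A$ and $B$. Suppose that $\cE\subseteq\cF\subseteq\alpha_{e_i}(\cE)$ for some $i$. Then there is an elementary equivalence $(R,S)$ from $A$ to $B$ in which $R$ is the matrix of the inclusion.
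\end{lemma}

\begin{proof}
Let $S$ be the matrix of $\alpha_{-e_i}:\cF\to\cE$. Composing this map with the inclusion in the two possible orders gives the restrictions of $\alpha_{-e_i}$ to $\cE$ and to $\cF$. So $RS=A_i$ and $SR=B_i$. Both maps commute with every $\alpha_{-e_j}$, which gives the remaining equations.
\end{proof}

Let $\Lambda$ be a finite, locally convex $k$-graph and take $T=\KP_K(\Lambda)$. For $n\in\Z^k$ put
\[
\cC_n=\operatorname{span}\{(s_\lambda s_\mu^*)[m]: s(\lambda)=s(\mu),\ m+d(\lambda)\le n\}\subseteq\widetilde T .
\]
These spaces increase with $n$, and $\alpha_l(\cC_n)=\cC_{n+l}$. By a \emph{letter} of $\Lambda$ we mean one of the finitely many elements $s_v$, $s_f$, $s_f^*$, where $v$ is a vertex and $f$ is an edge. The next proposition is where $\Lbar$ enters.

\begin{proposition}\label{prop:Cn}
Let $n\in\Z^k$.
\begin{enumerate}
\item $\cC_n$ is a direct sum, indexed by $\Lbar^0$, of algebras of finitely supported matrices over $K$.
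\item $\cC_n$ is generated as an algebra by the elements $t[m]$ for which $t$ is a letter, $m\le n$ and $m+\deg t\le n$.
\item $\cC_n$ is Markov, its system is $M_\Lambda$, and the class of $1[n]$ is $\one_\Lambda$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Consider the pairs $(m,\lambda)$ with $m\le n$ and $\lambda\in\Lambda^{\le n-m}$. Define the \emph{type} of such a pair to be $(s(\lambda),\,n-m-d(\lambda))$. It belongs to $\Lbar^0$ by the definition of $\Lambda^{\le n-m}$. Every $(v,l)\in\Lbar^0$ occurs, as the type of $(n-l,v)$.

If $(m,\lambda)$ and $(m',\mu)$ have the same type, then $(s_\lambda s_\mu^*)[m]$ is an element of $\cC_n$ supported in position $(m,m')$. It is nonzero because $s_\lambda^*(s_\lambda s_\mu^*)s_\mu=s_{s(\lambda)}$. By (KP3), these elements form mutually orthogonal families of matrix units, one family for each type.

To see that they span, take any $(s_\lambda s_\mu^*)[m]$ with $s(\lambda)=s(\mu)$ and $l:=n-m-d(\lambda)\ge0$. Put $m'=m+d(\lambda)-d(\mu)$. By (KP4),
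\[
(s_\lambda s_\mu^*)[m]=\sum_{\nu\in s(\lambda)\Lambda^{\le l}}(s_{\lambda\nu}s_{\mu\nu}^*)[m].
\]
Here $\lambda\nu\in\Lambda^{\le n-m}$ and $\mu\nu\in\Lambda^{\le n-m'}$, and the pairs $(m,\lambda\nu)$ and $(m',\mu\nu)$ both have type $(s(\nu),l-d(\nu))$. So each term is one of the matrix units.

(2) The listed elements lie in $\cC_n$. Conversely, factor $\lambda$ and $\mu$ into edges. This writes $(s_\lambda s_\mu^*)[m]$ as a product of elements $t[m']$ in which both $m'$ and $m'+\deg t$ are at most $m+d(\lambda)$.

(3) By (1), $\cC_n$ is Markov, and the basis of $V(\cC_n)$ consists of the classes of the idempotents $s_v[n-l]$ for $(v,l)\in\Lbar^0$. The class of $1[n]=\sum_v s_v[n]$ is therefore $\one_\Lambda$. The map $\alpha_{-e_i}$ sends $s_v[n-l]$ to $s_v[n-l-e_i]$. If $v\Lambda^{e_i}=\emptyset$, this represents the basis element $(v,l+e_i)$. Otherwise (KP4) gives
\[
s_v[n-l-e_i]=\sum_{f\in v\Lambda^{e_i}}(s_fs_f^*)[n-l-e_i].
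\]
If $l_j>0$ then $v\Lambda^{e_j}=\emptyset$, and so $s(f)\Lambda^{e_j}=\emptyset$ by the factorization property. Hence $f\in\Lambda^{\le l+e_i}$, and the term indexed by $f$ is a diagonal matrix unit of type $(s(f),l)$. This is the description of $M_i$ in Notation~\ref{not:bar}.
\end{proof}

Now suppose that $\KP_K(\Lambda)$ and $\KP_K(\Gamma)$ are graded Morita equivalent. Fix $T$, $p$ and $q$ as in Definition~\ref{def:morita}, and identify $pTp=\KP_K(\Lambda)$ and $qTq=\KP_K(\Gamma)$. Then $\widetilde T$ contains the algebras $\cC_n$ coming from $\Lambda$, and the corresponding algebras $\cD_n$ coming from $\Gamma$.

Since $p$ and $q$ are full and have degree $0$, there are finite sets $X\subseteq pTq$ and $Y\subseteq qTp$ of nonzero homogeneous elements such that
\begin{equation}\label{eq:full}
q=\sum_\iota y_\iota x_\iota,\qquad p=\sum_\kappa x'_\kappa y'_\kappa,
\end{equation}
with $x_\iota,x'_\kappa\in X$ and $y_\iota,y'_\kappa\in Y$, and with every term of degree $0$. There are only finitely many letters, so we can choose $N\in\N^k$ with the following properties.
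\begin{itemize}
\item[(N1)] $-N\le\deg z\le N$ for all $z\in X\cup Y$.
\item[(N2)] If $x\in X$, $y\in Y$, and $t$ is either $q$ or a letter of $\Gamma$, then $xty\in\KP_K(\Lambda)$ is a linear combination of elements $s_\lambda s_\mu^*$ of the same degree, with $s(\lambda)=s(\mu)$ and $d(\lambda)\le N$.
\item[(N3)] The same holds for $ytx\in\KP_K(\Gamma)$, where $t$ is either $p$ or a letter of $\Lambda$.
\end{itemize}

\begin{definition}
For $a,b\in\Z^k$, let $\cE_{a,b}$ be the subalgebra of $\widetilde T$ generated by $\cC_a$, $\cD_b$ and the elements $z[m]$ with $z\in X\cup Y$ and $m\le0$.
\end{definition}

It follows directly from the definition that $\alpha_{-e_i}(\cE_{a,b})\subseteq\cE_{a,b}$ and that
\begin{equation}\label{eq:sandwich}
\cE_{a,b}\subseteq\cE_{a,b+e_i}\subseteq\alpha_{e_i}(\cE_{a,b}),\qquad
\cE_{a,b}\subseteq\cE_{a+e_i,b}\subseteq\alpha_{e_i}(\cE_{a,b}).
\end{equation}

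\begin{proposition}\label{prop:ends}
The algebras $\cE_{N,-N}$ and $\cE_{-N,N}$ are Hom-finite, and the inclusions $\cC_N\subseteq\cE_{N,-N}$ and $\cD_N\subseteq\cE_{-N,N}$ induce isomorphisms on $V$.
\end{proposition}

\begin{proof}
By symmetry it is enough to treat $\cE=\cE_{N,-N}$. We verify the hypotheses of Lemma~\ref{lem:V}(3) for $\cC=\cC_N$. If $m\le-N$, then $m+\deg y_\iota\le0$ by (N1). So \eqref{eq:full} gives
\begin{equation}\label{eq:insert}
q[m]=\sum_\iota y_\iota[m]\;x_\iota[m+\deg y_\iota]\qquad(m\le-N),
\end{equation}
and every factor on the right is one of the generators of $\cE$.

\smallskip
\textsc{Claim 1:} $\cC_N$ generates $\cE$ as an ideal.

Let $m\le0$. For $x\in X$ we have $x[m]=p[m]\,x[m]$, and for $y\in Y$ we have $y[m]=y[m]\,p[m+\deg y]$. Both $p[m]$ and $p[m+\deg y]$ lie in $\cC_N$, so $x[m]$ and $y[m]$ lie in the ideal. By \eqref{eq:insert} the ideal contains $q[m]$ for $m\le-N$, and hence it contains $\cD_{-N}$. This accounts for all the generators of $\cE$.

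\smallskip
\textsc{Claim 2:} $\cC_N\,\cE\,\cC_N\subseteq\cC_N$.

We generate $\cD_{-N}$ by letters as in Proposition~\ref{prop:Cn}(2). Each generator of $\cE$ has its entries in one of $pTp$, $pTq$, $qTp$, $qTq$. So a nonzero product of generators that begins and ends in $\cC_N$ is a product of elements of $\cC_N$ and of blocks
\[
x[m]\;t_1[m_1]\cdots t_r[m_r]\;y[m'],
\]
where $r\ge0$, $x\in X$, $y\in Y$, $m\le0$, each $t_j$ is a letter of $\Gamma$, and each $m_j\le-N$. It suffices to show that such a block lies in $\cC_N$.

For $2\le j\le r$ write $t_j[m_j]=q[m_j]\,t_j[m_j]$, and expand $q[m_j]$ by \eqref{eq:insert}. The block becomes a sum of products of elements
\[
(x''t\,y'')[m''],\qquad x''\in X,\quad y''\in Y,\quad m''\le0,
\]
where $t$ is a letter of $\Gamma$, or $t=q$ in the case $r=0$. By (N2), each of these is a linear combination of elements $(s_\lambda s_\mu^*)[m'']$ with $m''+d(\lambda)\le N$. So it lies in $\cC_N$, which proves the claim.
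\end{proof}

\begin{proposition}\label{prop:middle}
Suppose that $a,b\le N$, and that $a=N$ or $b=N$. Then $\cE_{a,b}$ is Markov. If $\Lambda$ and $\Gamma$ have no sources, then $V(\cE_{a,b})$ has a finite basis.
\end{proposition}

\begin{proof}
The algebra $\alpha_{2N}(\cE_{N,-N})$ contains $\cC_{3N}$, $\cD_N$ and all the $z[m]$ with $m\le0$. So it contains $\cE_{a,b}$, which is therefore Hom-finite by Proposition~\ref{prop:ends}.

If $a=N$, the generators $z[m]$ lie in the ideal of $\cE_{a,b}$ generated by $\cC_a$, as in Claim~1. If $b=N$, they lie in the ideal generated by $\cD_b$ for the same reason. In either case $\cC_a$ and $\cD_b$ generate $\cE_{a,b}$ as an ideal. By Proposition~\ref{prop:Cn}(1), so does a set of idempotents indexed by $\Lbar^0\sqcup\overline\Gamma^0$. This set is countable, and it is finite when there are no sources. Now apply Lemma~\ref{lem:V}(2).
\end{proof}

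\begin{proof}[Proof of Theorem~\ref{thm:main}]
(1) Let $A$ be the system of $\cE_{N,N}$. The inclusion $\cC_N\subseteq\cE_{N,-N}$ commutes with the $\alpha_{-e_i}$. So by Propositions~\ref{prop:Cn} and~\ref{prop:ends}, the system of $\cE_{N,-N}$ is $M_\Lambda$. Raise $b$ from $-N$ to $N$ by adding one generator $e_i$ at a time. Each $\cE_{N,b}$ is Markov by Proposition~\ref{prop:middle}. Each step gives an elementary equivalence by \eqref{eq:sandwich} and Lemma~\ref{lem:elementary}. Hence $M_\Lambda\sim A$. Raising $a$ in $\cE_{a,N}$ shows in the same way that $M_\Gamma\sim A$. When there are no sources, all these systems are finite by Proposition~\ref{prop:middle}.

(2) Identify $\KP_K(\Gamma)$ with $\KP_K(\Lambda)$ by a graded isomorphism. Take $T$ to be the algebra of $2\times2$ matrices over $\KP_K(\Lambda)$, graded entrywise, with diagonal matrix units $p,q$ and off-diagonal matrix units $x,y$. We may take $X=\{x\}$ and $Y=\{y\}$.

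The idempotent $p[0]=\alpha_{-N}(p[N])$ has class $\one_\Lambda M_1^{N_1}\cdots M_k^{N_k}$ in $V(\cC_N)$. The matrices $R$ in Lemma~\ref{lem:elementary} are induced by inclusions, so they carry the class of $p[0]$ along the chain in (1). Together with \eqref{eq:shiftpoint}, this gives $(M_\Lambda,\one_\Lambda)\sim(A,u)$, where $u$ is the class of $p[0]$ in $V(\cE_{N,N})$. Likewise $(M_\Gamma,\one_\Gamma)\sim(A,u')$, where $u'$ is the class of $q[0]$. Finally $p[0]=x[0]y[0]$ and $q[0]=y[0]x[0]$, so $u=u'$.
\end{proof}

We turn to the converse for $k=1$. For graphs without sources, it is known that strong shift equivalence implies graded Morita equivalence \cite{BP,H2}. We give the argument because we need it for pointed systems and infinite matrices.

\begin{definition}\label{def:groupoid}
Let $(A,u)$ be a pointed $1$-system. Form the graph with $A(v,w)$ edges of range $v$ and source $w$, and let $\sigma$ be the shift on its infinite paths $\xi=f_1f_2\cdots$. Let $Z(A,u)$ be the compact space of pairs $(c,\xi)$, where $\xi$ is an infinite path and $1\le c\le u(r(\xi))$. Define
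\[
G(A,u)=\{((c,\xi),\,l-l',\,(c',\eta))\in Z(A,u)\times\Z\times Z(A,u): l,l'\in\N,\ \sigma^l\xi=\sigma^{l'}\eta\}.
\]
This is an ample Hausdorff groupoid, graded by the middle coordinate. The subset given by a fixed pair $(l,l')$ is open, and it carries the topology of a subspace of $Z(A,u)\times Z(A,u)$. We call $u$ \emph{full} if every infinite path $\xi$ satisfies $\sigma^l\xi=\sigma^{l'}\eta$ for some $l,l'$ and some $\eta$ with $u(r(\eta))>0$.
\end{definition}

A path of $E$ that stops at a source has a unique continuation along the head added there. So $G(M_E,\one_E)$ is the boundary-path groupoid $G_E$, and $\one_E$ is full. The Steinberg algebra of $G_E$ over $K$ is graded isomorphic to $L_K(E)$ \cite{CS}.

\begin{lemma}\label{lem:groupoid}
Let $R$ and $S$ be admissible, and let $(RS,u)$ be a pointed $1$-system. Then $G(RS,u)$ and $G(SR,uR)$ are isomorphic as graded topological groupoids. If $u$ is full, then so is $uR$.
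\end{lemma}

\begin{proof}
Form the bipartite graph with edges $\rho$ counted by $R$ and edges $\tau$ counted by $S$. Identify the edges for $RS$ with the paths $\rho\tau$, and the edges for $SR$ with the paths $\tau\rho$. For each index $w$ of $SR$, identify $\{1,\dots,(uR)(w)\}$ with the set of pairs $(c,\rho)$ such that $s(\rho)=w$ and $1\le c\le u(r(\rho))$. For $\xi=(\rho_1\tau_1)(\rho_2\tau_2)\cdots$ put $\xi'=(\tau_1\rho_2)(\tau_2\rho_3)\cdots$. Then
\[
(c,\xi)\longmapsto((c,\rho_1),\xi')
\]
is a homeomorphism of $Z(RS,u)$ onto $Z(SR,uR)$. If $\sigma^l\xi=\sigma^{l'}\eta$, then $\sigma^l\xi'=\sigma^{l'}\eta'$, and this in turn implies $\sigma^{l+1}\xi=\sigma^{l'+1}\eta$. So the homeomorphism induces a graded isomorphism of topological groupoids.

Now suppose that $u$ is full, and let $\zeta$ be an infinite path for $SR$. Deleting the first $\tau$ from $\zeta$ gives a path $\xi$ for $RS$ with $\xi'=\sigma\zeta$. Choose $\eta$ with $u(r(\eta))>0$ and $\sigma^l\xi=\sigma^{l'}\eta$. Then $(uR)(r(\eta'))>0$ and $\sigma^{l+1}\zeta=\sigma^{l'}\eta'$.
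\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:graphs}]
(2) Theorem~\ref{thm:main}(2) shows that (a) implies (b), and Lemma~\ref{lem:groupoid} shows that (b) implies (c). Passing to Steinberg algebras shows that (c) implies (a).

(1) Graded Morita equivalence implies $M_E\sim M_F$ by Theorem~\ref{thm:main}(1). Conversely, suppose that $M_E\sim M_F$. Carrying $\one_E$ along the chain with Lemma~\ref{lem:groupoid}, we obtain a full vector $u$ such that $G_E$ is graded isomorphic to $G(M_F,u)$. The unit space of $G(M_F,u+\one_F)$ is the disjoint union of two clopen sets, over which the groupoid restricts to $G(M_F,u)$ and to $G_F$. Both sets meet every orbit, because $u$ and $\one_F$ are full. So their characteristic functions are complementary full idempotents of degree $0$ in the Steinberg algebra of $G(M_F,u+\one_F)$. The two corners are $L_K(E)$ and $L_K(F)$, as Definition~\ref{def:morita} requires.

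Finally, suppose that $E$ and $F$ have no sources. If the algebras are graded Morita equivalent, then Theorem~\ref{thm:main}(1) gives a strong shift equivalence through finite matrices, so the edge shifts are conjugate \cite[Theorem~7.2.7]{LM}. Conversely, suppose that the edge shifts are conjugate. Deleting a vertex that emits no edges does not change the edge shift, and it is an elementary equivalence:
\[
\begin{pmatrix}A&0\\ a&0\end{pmatrix}=\begin{pmatrix}A\\ a\end{pmatrix}\begin{pmatrix}I&0\end{pmatrix},
\qquad
A=\begin{pmatrix}I&0\end{pmatrix}\begin{pmatrix}A\\ a\end{pmatrix}.
\]
So we may assume that $M_E$ and $M_F$ have no zero rows or columns. By Williams' decomposition theorem \cite[Section~7.1]{LM}, the graphs are then joined by state splittings and amalgamations. Each of these is an elementary equivalence by admissible matrices, so $M_E\sim M_F$.
\end{proof}

\begin{remark}
The conditions on matrices in Theorem~\ref{thm:graphs} do not involve $K$. So for finite graphs, graded isomorphism and graded Morita equivalence of Leavitt path algebras are independent of the field. Moreover, by (2)(c), if there is any graded isomorphism $L_K(E)\cong L_K(F)$, then there is one that preserves the diagonal. In that case there is also an isomorphism $C^*(E)\cong C^*(F)$ that preserves the diagonal and intertwines the gauge actions.
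\end{remark}

\section{Examples}\label{sec:examples}

We begin with the application to Hazrat's conjectures, and then illustrate two features of Theorem~\ref{thm:main}.

Let $E$ be a finite graph without sources, with adjacency matrix $A$. Its \emph{dimension group} $\Delta_A$ is the direct limit of copies of $\Z^{E^0}$ under multiplication by $A$. It is ordered by the images of the nonnegative vectors, and $A$ induces an order automorphism $\delta_A$ of it. Write $[u]$ for the image of a vector $u$ from the first stage. The ordered $\Z[t,t^{-1}]$-module $\Kgr(L_K(E))$ is $(\Delta_A,\delta_A)$, and the class of the identity is $[\one_E]$ \cite{AP,H2}.

\begin{theorem}\label{thm:false}
There are finite directed graphs $E$ and $F$ without sources such that, for every field $K$,
\begin{enumerate}
\item $L_K(E)$ and $L_K(F)$ are purely infinite simple;
\item there is an isomorphism of ordered $\Z[t,t^{-1}]$-modules $\Kgr(L_K(E))\to\Kgr(L_K(F))$ that preserves the class of the identity;
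\item $L_K(E)$ and $L_K(F)$ are not graded Morita equivalent, even as rings. In particular they are not graded isomorphic.
\end{enumerate}
\end{theorem}

\begin{proof}
Kim and Roush \cite{KR} found primitive matrices $A$ and $B$ over $\N$, of spectral radius greater than $1$, that are shift equivalent but not strong shift equivalent. Let $E$ be the graph of $A$. By Krieger's theorem \cite[Section~7.5]{LM}, there is an order isomorphism $\theta:\Delta_A\to\Delta_B$ that intertwines $\delta_A$ and $\delta_B$.

Write $\theta[\one_E]=\delta_B^{-n}[u]$, where $u$ is a nonzero vector over $\N$. We may replace $(u,n)$ by $(uB^m,n+m)$. Since $B$ is primitive, we may therefore assume that every entry of $u$ is positive. Replacing $\theta$ by $\delta_B^n\theta$, we may also assume that $\theta[\one_E]=[u]$.

It remains to realize $[u]$ as the class of the identity. Let $J=\{(v,c):1\le c\le u(v)\}$, where $v$ runs through the indices of $B$. Define admissible matrices by
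\[
R(v,(w,c))=\delta_{c,1}\,B(v,w),\qquad S((v,c),w)=\delta_{v,w}.
\]
Then $RS=B$. Let $F$ be the graph of $SR$. It is finite and has no sources. The matrix $S$ induces an order isomorphism $\Delta_{SR}\to\Delta_B$ that intertwines the shifts, and $\one_FS=u$. This proves (2).

The Leavitt path algebras of $A$ and $B$ are purely infinite simple, because their graphs are strongly connected and are not cycles. By Theorem~\ref{thm:graphs}(1), $L_K(F)$ is Morita equivalent to the algebra of $B$. This proves (1).

If $L_K(E)$ and $L_K(F)$ were graded Morita equivalent as $K$-algebras, Theorem~\ref{thm:main}(1) would join $A$ to $SR$, and hence to $B$, by a strong shift equivalence through finite matrices. This contradicts the choice of $A$ and $B$.

Now suppose that they were graded Morita equivalent as rings, through a graded ring $T$ with idempotents $p$ and $q$. Both algebras have center $K$ \cite{AC}, and the center of $T$ maps isomorphically onto the center of each full corner. So $T$ is a graded $K$-algebra for which the identification $pTp\cong L_K(E)$ is linear. The identification $qTq\cong L_K(F)$ is then semilinear for some automorphism of $K$. We can make it linear by composing with the graded ring automorphism of $L_K(F)$ that applies the inverse automorphism to the coefficients. This returns us to the previous case and proves (3).
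\end{proof}

\begin{remark}
Since $A$ and $B$ are primitive and shift equivalent, the stabilizations of their graph $C^*$-algebras are isomorphic by an isomorphism that intertwines the gauge actions \cite{BK}. So the graded algebra carries strictly more information than the $C^*$-algebra with its gauge action. In the $C^*$-algebra, a generator coming from one graph can only be approximated by polynomials in the generators of the other, and there is no bound $N$ as in (N2).
\end{remark}

\begin{example}\label{ex:nonss}
The algebras that interpolate between two graphs need not be semisimple. Let $E$ have one vertex and two edges, and let $a,b,a^*,b^*$ be the corresponding generators of $L_K(E)$. Put $\varepsilon=ab^*$. The assignments
\[
a\mapsto a,\qquad b\mapsto b+a\varepsilon,\qquad a^*\mapsto a^*-\varepsilon b^*,\qquad b^*\mapsto b^*
\]
preserve the defining relations and fix $\varepsilon$. They define a graded automorphism, of the kind studied in \cite{KN}; its inverse is obtained by changing the sign of $\varepsilon$ in these formulas.

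Let $\cD_0$ be the image of $\cC_0$ under this automorphism, and let $\cE$ be the algebra generated by $\cC_0$ and $\cD_0$. Then $\cE$ contains $a^*[0]\,(b+a\varepsilon)[-1]=\varepsilon[0]$. Since $\varepsilon[m]\in\cC_0$ for $m<0$, it is generated by $\cC_0$ and $\varepsilon[0]$. Now $\cC_0\cong M_\infty(K)$ has minimal idempotent $1[0]$, and $\varepsilon^2=0$. Hence
\[
\cE\cong M_\infty\bigl(K[\varepsilon]/(\varepsilon^2)\bigr).
\]
This is not one of the algebras described in Proposition~\ref{prop:Cn}. Nevertheless $V(\cE)=\N$, and the system of $\cE$ is the matrix $(2)$.
\end{example}

\begin{example}\label{ex:rank2}
The converse of Theorem~\ref{thm:main} fails for $k=2$. Take one vertex, two edges $f_1,f_2$ of degree $e_1$, and two edges $g_1,g_2$ of degree $e_2$. The factorization rule $f_ig_j=g_jf_i$ gives an aperiodic $2$-graph, and the rule $f_ig_j=g_if_j$ gives a periodic one. The two graphs have the same pointed system. The Kumjian--Pask algebra of the first is simple and that of the second is not \cite{ACaHR}, so they are not Morita equivalent.
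\end{example}

\section{Additional questions}\label{sec:questions}

Theorem~\ref{thm:graphs} leaves the ungraded classification open. The natural guess is that Morita equivalence of the Leavitt path algebras of finite, strongly connected graphs is the same as flow equivalence. The test case is whether the Leavitt algebra $L_2$ is isomorphic to the algebra of its Cuntz splice; see \cite{CH}. Our proof uses a single action $\alpha$ under which both chains of subalgebras are translated, and an ungraded isomorphism does not supply one.

We have also assumed that the graphs are finite. Sources cause no difficulty, although they make $\Lbar$ infinite. With infinite receivers, however, there are infinitely many letters, and a bound $N$ as in (N2) need not exist. We do not know whether a graded isomorphism between the Leavitt path algebras of two such graphs forces their groupoids to be isomorphic.

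Finally, Example~\ref{ex:rank2} shows that a complete invariant for $k\ge2$ has to record the factorization rule as well as the matrices. The chain $\cE_{a,b}$ exists in every rank, and we have used only its monoids of idempotents. It would be interesting to know whether the bimodules attached to its inclusions lead to a usable classification of Kumjian--Pask algebras up to graded Morita equivalence.

\end{document}
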